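\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\hP}{\hat{\mathcal P}}

\begin{document}

\title{Nonlinear stability of smooth transonic flows and of the Parker wind under multidimensional perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
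\maketitle

\begin{abstract}
We study the large time behavior of the full compressible Euler system in two and three dimensions near a smooth transonic flow. The background is a one dimensional flow in a spherical shell, a periodic duct or a more general warped product, and its Mach number increases up to the sonic point. The Bernoulli function, the entropy and the tangential velocity are prescribed at the entrance. The perturbations have no symmetry and carry vorticity and entropy. We prove that the flow is nonlinearly exponentially stable in $H^s$, $s\geq3$, if and only if $(c^2-u^2)/R^2$ has a negative derivative from the entrance up to the sonic point, where $R$ is the radius of the cross section. In particular, the Parker solar wind is stable in every shell for all $1\leq\gamma<5/3$, while the Bondi accretion flow is exponentially stable exactly when the entrance lies inside a critical radius. The proof combines a multiplier which exploits the positive acceleration at the sonic point with an equipartition identity that remains valid for rotational flows.
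\end{abstract}

\section{Introduction and the main results}

\subsection{The motivations}

A gas may accelerate through the speed of sound without forming a shock. This happens in a de Laval nozzle \cite{CF}, in Parker's model of the solar wind \cite{P58} and in Bondi's model of accretion \cite{Bondi}. In each case the steady flow is singled out by the requirement that it pass smoothly through a singular point of an ordinary differential equation. It is then natural to ask whether the flow survives a disturbance. For the solar wind this question goes back to the linearized analyses of Parker \cite{P66}, Carovillano and King \cite{CK} and Jockers \cite{Jockers}. See also \cite{Velli}, and \cite{Shiv}, where the question is described as not completely resolved.

The first nonlinear stability theorem for a smooth sonic transition in a finite nozzle was obtained very recently by Ohnawa and Suzuki \cite{OS}, for the quasi one dimensional barotropic model. In several dimensions, the nonlinear theory known to us concerns steady perturbations only. This leaves the following question.

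\medskip
{\bf Problem.} \textit{Is a smooth accelerating transonic flow, such as the Parker wind, asymptotically stable for the multidimensional unsteady Euler system, under perturbations which have no symmetry and carry vorticity?}
\medskip

We answer it, for one dimensional background flows, by a necessary and sufficient condition.

\subsection{The Euler system and the boundary conditions}

Let $n\in\{2,3\}$, and let $\Sigma$ be a flat torus or the round sphere of dimension $n-1$. Fix $L_0<0<L_1$ and smooth functions $R>0$, $a>0$ and $\Phi$ on $[L_0,L_1]$. We equip
\[
\Omega=\{(x,y):L_0<x<L_1,\ y\in\Sigma\}
\]
with the metric $dx^2+R^2(x)ds_\Sigma^2$ and the measure $a(x)\,dx\,dy$. The divergence is taken with respect to this measure. Consider
\begin{equation}\label{euler}
\p_t\rho+\dv(\rho\bu)=0,\qquad D\bu+\frac1\rho\nabla p+\nabla\Phi=0,\qquad DS=0,\qquad D=\p_t+\nabla_{\bu}.
\end{equation}
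The gas is described by a smooth enthalpy $i(p,S)$ with $\p_pi=1/\rho>0$ and $c^{-2}=\p_p\rho>0$. We put $\theta=\p_Si$ and $B=\frac12|\bu|^2+i+\Phi$. A polytropic gas is one with $p=e^S\rho^\gamma$, $\gamma\geq1$.

The choice $\Sigma=\mathbb S^2$, $R=r$, $a=r^2$ gives the Euler system in a spherical shell of $\mathbb R^3$. The choice $R=a=1$ gives a periodic duct with an external force. The choice $n=2$, $R=1$, $\Phi=0$ gives the unsteady form of the quasi two dimensional nozzle model of Weng and Xin \cite{WX}.

Write $\bu=u_1\p_x+\bu_\tau$ with $\bu_\tau$ tangent to $\Sigma$. At the subsonic entrance we impose the reservoir conditions
\begin{equation}\label{bc}
(B-\bar B,\ \bu_\tau,\ S-\bar S)=g(t,y)\qquad\text{on }x=L_0,
\end{equation}
where $\bar B$ and $\bar S$ are the background constants. The exit is supersonic and carries no condition.

\subsection{One dimensional smooth transonic flows}

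A \emph{background flow} is a smooth steady solution $(\bar\rho(x),\bar\bu=\bar u(x)\p_x,\bar S)$ with $\bar u>0$, for which $a\bar\rho\bar u$, $\bar B$ and $\bar S$ are constant and $\bar M=\bar u/\bar c$ satisfies
\begin{equation}\label{A}
\bar M'>0\ \text{ on }[L_0,0),\qquad \bar M(0)=1,\qquad \bar M>1\ \text{ on }(0,L_1].
\end{equation}
The stability will be decided by the condition
\begin{equation}\label{N}
\Lambda'(x)<0\quad\text{for all }x\in[L_0,0],\qquad\text{where }\ \Lambda=\frac{\bar c^2-\bar u^2}{R^2}.
\end{equation}
At $x=0$ it says that $\bar M'(0)>0$. For $x<0$, the function $\Lambda$ is the potential in which sound rays move, and at a critical point of $\Lambda$ a ray can travel along $\Sigma$ forever.

\begin{proposition}\label{parker}({\bf The Parker wind and the Bondi flow.})
Consider a polytropic gas in $\mathbb R^3\setminus\{0\}$ with $1\leq\gamma<5/3$ and $\Phi=-m/r$, $m>0$. Fix $\bar S$ and $\bar B>0$. There are a radius $r_*$, a smooth radial outflow and a smooth radial inflow, which satisfy \eqref{A} with $x=r-r_*$ and $x=r_*-r$ respectively, in every shell $0<r_0<r<r_1$ containing $r_*$. The outflow always satisfies \eqref{N}. There is $r_\sharp\in(r_*,\infty)$ such that the inflow satisfies \eqref{N} if and only if $r_1<r_\sharp$.
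\end{proposition}

\begin{proof}
The existence is classical. Let $\nu=2(\gamma-1)/(\gamma+1)\in[0,\frac12)$. Conservation of mass makes $\bar c^2$ a constant multiple of $(r^2\bar M)^{-\nu}$. Bernoulli's law becomes $f(\bar M)=h(r)$, where
\begin{align*}
&f=M^{-\nu}\Big(\frac{M^2}2+\frac1{\gamma-1}\Big),&&h=C_0r^{2\nu}\Big(\bar B+\frac mr\Big)&&(\gamma>1),\\
&f=\frac{M^2}2-\ln M,&&h=2\ln r+\frac m{\bar c^2r}+C_0&&(\gamma=1),
\end{align*}
and $C_0$ depends on the mass flux. Both functions tend to $+\infty$ at $0$ and at $\infty$. Each has a single critical point, which is a nondegenerate minimum, at $M=1$ and at some $r_*$ respectively. Choose $C_0$ so that the minima agree. Then
\[
F=\operatorname{sgn}(M-1)\sqrt{f-\min f},\qquad H=\operatorname{sgn}(r-r_*)\sqrt{h-\min h}
\]
are increasing diffeomorphisms of $(0,\infty)$ onto $\mathbb R$. The two flows are given by $\bar M=F^{-1}(\pm H(r))$, and both have $d\bar M/dx>0$.

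For the outflow, $\bar c$ is nonincreasing, so $\Lambda=\bar c^2(1-\bar M^2)/r^2$ satisfies \eqref{N}. For the inflow, $\Lambda(r_*)=0$, $\frac{d\Lambda}{dr}(r_*)>0$, and $\Lambda\to0$ as $r\to\infty$ because $\bar c$ stays bounded. Take $r_\sharp$ to be the first critical point of $\Lambda$ beyond $r_*$.
\end{proof}

\begin{remark}\label{examples}
Let the gas be polytropic. Suppose first that $R=1$, and that either $a=1$ or $\Phi=0$. Then $\bar c$ does not increase with $\bar M$, so \eqref{N} is equivalent to $\bar M'(0)>0$. Thus the flows with positive acceleration in \cite{WX,WX3} satisfy \eqref{N}, and the smooth flows with zero acceleration in \cite{WX} do not.

Suppose next that $\Phi=0$ and $a=R^{n-1}$. This is a curved model of a nozzle whose cross section contracts uniformly. Then $\bar c'/\bar c=-\frac{\gamma-1}2\bar M^2\bar u'/\bar u$ and $a'/a=(\bar M^2-1)\bar u'/\bar u$. Hence \eqref{N} holds exactly when $\bar M'(0)>0$ and
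\[
(n-1)(\gamma+1)\bar M^2>2(1-\bar M^2)^2\qquad\text{at }x=L_0 .
\]
For $n=3$ and $\gamma=7/5$, the threshold for the entrance Mach number is about $0.49$.
\end{remark}

\subsection{The stability under multidimensional perturbations}

We describe a state near the background by $W=(q,v,\sigma)$, where
\begin{equation}\label{W}
v=\bu-\bar\bu,\qquad\sigma=S-\bar S,\qquad b:=\bar cq+\bar uv_1+\bar\theta\sigma=B-\bar B .
\end{equation}
This is a smooth change of unknowns, and $q=(p-\bar p)/(\bar\rho\bar c)+O(|W|^2)$. The condition \eqref{bc} becomes linear:
\[
\cB W:=(b,v_\tau,\sigma)|_{x=L_0}=g .
\]
Put $|g(t)|_k=\sum_{j\leq k}\|\p_t^jg(t)\|_{H^{k-j}(\Sigma)}$. The data $(W_0,g)$ are called \emph{admissible} if they are smooth and satisfy the usual compatibility conditions of all orders at $t=0$, $x=L_0$. Throughout, $s\geq3$ is a fixed integer.

\begin{theorem}\label{main}
Let the background flow satisfy \eqref{A} and \eqref{N}. There are $\epsilon_0,\mu,C>0$ with the following property. For admissible data with
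\[
\|W_0\|_{H^s(\Omega)}+\sup_{t\geq0}|g(t)|_s\leq\epsilon_0,
\]
the problem \eqref{euler}--\eqref{bc} with $W(0)=W_0$ has a unique global smooth solution, and
\begin{equation}\label{est1}
\|W(t)\|_{H^s}\leq Ce^{-\mu t}\|W_0\|_{H^s}+C\sup_{t'\leq t}e^{-\mu(t-t')}|g(t')|_s .
\end{equation}
Any two such solutions satisfy
\begin{equation}\label{est2}
\|(W-\tilde W)(t)\|_{H^{s-1}}\leq Ce^{-\mu t}\|W_0-\tilde W_0\|_{H^{s-1}}+C\sup_{t'\leq t}e^{-\mu(t-t')}|(g-\tilde g)(t')|_{s-1}.
\end{equation}
\end{theorem}

The condition \eqref{N} cannot be weakened.

\begin{theorem}\label{sharp}
Let the background flow satisfy \eqref{A} but not \eqref{N}, and let $g=0$. Then there do not exist $\epsilon_0>0$ and a bounded function $\varkappa(t)$ tending to $0$ such that every $W_0\in C_c^\infty(\Omega)$ with $\|W_0\|_{H^s}\leq\epsilon_0$ generates a global smooth solution with $\|W(t)\|_{H^s}\leq\varkappa(t)\|W_0\|_{H^s}$.
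\end{theorem}

By Proposition \ref{parker}, the Parker wind is therefore nonlinearly exponentially stable in every shell, and the Bondi flow is so exactly when $r_1<r_\sharp$. The stability is inherited by nearby steady flows, which need not be symmetric or irrotational.

\begin{corollary}\label{steady}
Assume \eqref{A} and \eqref{N}. If $g=g(y)$ is smooth and small in $H^s(\Sigma)$, there is a steady solution $W_g$ with $\|W_g\|_{H^s}\leq C\|g\|_{H^s}$. It is unique in a fixed small ball of $H^s(\Omega)$. Its sonic set is a graph $x=\xi(y)$ with $\|\xi\|_{C^1}\leq C\|g\|_{H^s}$. Every solution in Theorem \ref{main} with this $g$ satisfies
\[
\|W(t)-W_g\|_{H^{s-1}}\leq Ce^{-\mu t}\|W_0-W_g\|_{H^{s-1}}.
\]
\end{corollary}

In \cite{OS} the mass flux is prescribed at the entrance. We can treat this condition for monotone flows, which include the isothermal Parker wind and the flows with $R=1$ and positive acceleration in Remark \ref{examples}.

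\begin{theorem}\label{flux}
Assume \eqref{A}, and $\bar u'>0$, $\bar c'\leq0$, $R'\geq0$ on $[L_0,0]$. Then Theorem \ref{main} and Corollary \ref{steady} remain true when $B-\bar B$ is replaced by $\rho u_1-\bar\rho\bar u$ in \eqref{bc}, with $q$ defined by \eqref{newq}.
\end{theorem}

\begin{remark}
By uniqueness, the solution inherits any reflection symmetry of the data. So the results apply to strips and rectangular ducts with slip walls, for data whose reflections are smooth. Curved walls are not covered, and the constants depend on the bounded domain $\Omega$. Theorem \ref{sharp} excludes a uniform rate of decay in $H^s$. It does not assert that perturbations grow.
\end{remark}

We turn to earlier work. Smooth steady transonic flows in several dimensions were studied by Kuz'min \cite{Kuzmin} and by Wang and Xin \cite{WangXin}. Weng and Xin \cite{WX} proved the structural stability of flows with positive acceleration for their quasi two dimensional model, by a multiplier for a Keldysh type equation. Their approach was extended to three dimensional irrotational and Beltrami flows in \cite{WX3}. Related results are \cite{BDX} for the Euler--Poisson system and \cite{WY} for three dimensional spiral flows with vorticity.

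For the unsteady problem, Moncrief \cite{Moncrief} treated linear potential perturbations of spherical accretion. Hong, Hsu, Lin and Liu \cite{HHLL} proved linear stability in a quasi one dimensional nozzle. Rauch, Xie and Xin \cite{RXX} proved the nonlinear stability of quasi one dimensional transonic shocks. The closest result is that of Ohnawa and Suzuki \cite{OS}, who couple a weighted energy near the sonic point with an argument along characteristics in the subsonic region. They work in one space dimension, where there is no vorticity and no transversal ray, and where positive acceleration alone gives stability. To our knowledge, Theorem \ref{main} is the first nonlinear asymptotic stability result for a smooth sonic transition in more than one space dimension.

The proof has the following ingredients.
\begin{enumerate}[(i)]
\item The starting point is the key observation of \cite{WX}: positive acceleration gives a multiplier of the right sign, and the sign improves with each derivative across the sonic surface. Their inequality $2\bar k_1+(2j-1)\bar k_{11}'<0$ becomes here the positivity of $(2j+1)\bar M'(0)$ on the kernel of the normal coefficient matrix. Under the analogy of \cite{Unruh}, this is the red-shift effect of \cite{DR}. We apply the multiplier to the first order system in the manner of Friedrichs \cite{Fr}. A weight for the whole system, with $B$ as an unknown, is also used for steady flows in \cite{WY}.
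\item A weight alone is not enough under \eqref{N}. We add a multiple of the difference between potential and kinetic energy, as in Morawetz's estimates for wave equations \cite{Mor}. For differentiated solutions this difference is controlled by the vorticity with no loss of derivatives. The resulting quadratic form can be made positive under exactly the condition \eqref{N}.
\item This gives a damping estimate up to lower order terms, which we remove by a spectral argument. For this general scheme in one dimension see \cite{RXX,RZ}. The necessity of \eqref{N} comes from wave packets on trapped rays, an idea due to Ralston \cite{Ralston}.
\end{enumerate}

Section \ref{linear} contains the linear estimates. Section \ref{nonlinear} proves Theorems \ref{main} and \ref{flux} and Corollary \ref{steady}. Theorem \ref{sharp} is proved in Section \ref{necessity}.

\section{The energy estimates for the linearized problem}\label{linear}

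\subsection{The reformulation}\label{reform}

We identify vector fields with one-forms and write $\iota$ for the interior product. The system \eqref{euler} is equivalent to
\begin{equation}\label{crocco}
\begin{cases}
c^{-1}(DB-\bu\cdot D\bu-\theta DS-u_1\Phi')+c\dv\bu=0,\\
\p_t\bu+\iota_{\bu}d\bu+dB-\theta\,dS=0,\\
DS=0 .
\end{cases}
\end{equation}
The first equation is $Dp/(\rho c)+c\dv\bu=0$. Let $\hat W$ be a given small perturbation, and let $\hat\bu,\hat c,\hat\theta,\hat D$ be the corresponding quantities. For $V=(q,v,\sigma)$ and $b=\bar cq+\bar uv_1+\bar\theta\sigma$, set
\begin{equation}\label{P}
\hP V=\begin{pmatrix}
\hat c^{-1}(\hat Db-\hat\bu\cdot\hat Dv-\hat\theta\hat D\sigma)+\hat c\dv v+\ell(x)V\\
\p_tv+\iota_{\hat\bu}dv+db-\hat\theta\,d\sigma\\
\hat D\sigma
\end{pmatrix}.
\end{equation}
Here $\ell(x)W$ is the linear part in $W$ of $c\dv\bar\bu-c^{-1}(\bu\cdot\nabla_{\bu}\bar\bu+u_1\Phi')$, an expression which vanishes at $W=0$. We study the problem
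\begin{equation}\label{lin}
\hP V+EV=0\ \text{ in }(0,T)\times\Omega,\qquad\cB V=g,
\end{equation}
where $E$ is a small matrix. Since $d\bar\bu=0$ and $\bar B,\bar S$ are constant, a solution $W$ of \eqref{euler}--\eqref{bc} solves \eqref{lin} with $\hat W=W$ and with $E$ a smooth function of $W$ vanishing at $W=0$.

For $\hat W=0$, the operator $\hP$ is the linearization $\cL$ at the background. With $\bar D=\p_t+\nabla_{\bar\bu}$ and a smooth function $e_0(x)$, it reads
\begin{equation}\label{L}
\cL V=\Big(\bar c\bar D\frac q{\bar c}+\frac{\bar c}{\bar\rho}\dv(\bar\rho v)+e_0\sigma,\ \ \bar Dv+\nabla_v\bar\bu+\nabla(\bar cq)+\sigma\nabla\bar\theta,\ \ \bar D\sigma\Big).
\end{equation}
We use frames which are parallel along the $x$-lines. Then the coefficient of $\p_x$ in $\cL$ is the symmetric matrix $A(x)$ given by
\[
V\cdot AV=\bar u|V|^2+2\bar cqv_1 .
\]

Let $\Theta V=(\tilde q,v,\sigma)$ with $\tilde q=(b-\hat\bu\cdot v-\hat\theta\sigma)/\hat c$, so that $\Theta=I$ for $\hat W=0$. Up to terms of order zero, $\hP V$ equals $(\hat D\tilde q+\hat c\dv v,\ \hat Dv+\hat c\nabla\tilde q,\ \hat D\sigma)$. Hence
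\begin{equation}\label{sym}
\Theta^T\hP=\cL+\cE^\mu\nabla_\mu+\cE,
\end{equation}
where the index runs over time and space and the matrices $\cE^\mu$ are symmetric. Both $\cE^\mu$ and $\cE$ are smooth functions of $\hat W$ vanishing at $\hat W=0$.

At the exit $A$ is positive definite. At the entrance $A$ is invertible and has one negative eigenvalue. The kernel of $\cB$ is the line $v_\tau=0$, $\sigma=0$, $q=-\bar Mv_1$, on which $V\cdot AV=-\bar u(1-\bar M^2)v_1^2$. Therefore
\begin{equation}\label{diss}
-V\cdot AV\geq c_0|V|^2-C|\cB V|^2\qquad\text{on }x=L_0 .
\end{equation}
Here and below $c_0$ and $C$ are positive constants independent of $T$, while $C_T$ may increase with $T$. For small $\hat W$, the problem is thus symmetric hyperbolic, with a noncharacteristic boundary and maximal strictly dissipative boundary conditions.

Let $\cX^k=\bigcap_{j\leq k}C^j([0,T];H^{k-j}(\Omega))$ and $\tn V_k=\sum_{j\leq k}\|\p_t^jV(t)\|_{H^{k-j}}$. We use two classical facts about problems of this kind; see \cite{RM}, \cite[Appendix A]{Schochet} and \cite[Chapters 9 and 11]{BS}.
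\begin{enumerate}[(a)]
\item For the linear problem $\cL V=0$, $\cB V=0$, initial data in $H^k$ satisfying the compatibility conditions up to order $k-1$ give a unique solution in $\cX^k$, which depends continuously on the data. Such data for $k=2$ are dense among those for $k=1$.
\item For the nonlinear problem, admissible data small in $H^s$ give a unique local smooth solution. It can be continued as long as its $H^s$ norm stays small.
\end{enumerate}

Let $\Gamma$ denote $\p_t$ or one of the standard translations or rotations of $\Sigma$, acting by the Lie derivative. Let $\Gamma^I$ denote a product of $|I|$ such fields. They commute with $\cL$, $\cB$, $d$ and $\p_x$, and $\tn V_k$ is equivalent to $\sum_{j+|I|\leq k}\|\p_x^j\Gamma^IV\|_{L^2}$.

Fix $1\leq k\leq s$. Our hypothesis on the coefficients is that $\hat W\in\cX^s$, $E\in\cX^{\max\{k,2\}}$ and
\begin{equation}\label{H}
\tn{\hat W}_s+\tn E_{\max\{k,2\}}\leq\delta\qquad\text{on }[0,T].
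\end{equation}
Since $n\leq3$ and $s\geq3$, the Sobolev inequalities give
\begin{equation}\label{prod}
\tn{fV}_k\leq C\tn f_{\max\{k,2\}}\tn V_k,\qquad\tn{[\p^I,f]\p V}_{k-|I|}\leq C\tn f_s\tn V_k\quad(|I|\leq k),
\end{equation}
where $\p$ stands for $\p_x$ or $\Gamma$. They also show that $\cE^\mu=O(\delta)$ in $C^1$. Solving \eqref{lin} for $\p_tV$ and using \eqref{prod} repeatedly, one gets $\tn V_j\leq C\|V\|_{H^j}$ for $j\leq k$.

\subsection{The multiplier}

Put $\alpha=\bar u'/\bar u$, $\beta=-\bar c'/\bar c$ and $\varrho=R'/R$. Then
\begin{equation}\label{ids}
\alpha+\beta=\frac{\bar M'}{\bar M},\qquad\alpha\bar M^2+\varrho(1-\bar M^2)+\beta=-\frac{R^2\Lambda'}{2\bar c^2}.
\end{equation}
For $V=(q,v,\sigma)$ define
\[
Q_{\kappa,\chi}(V)=(\kappa+\beta+\chi)q^2+\frac{2\kappa}{\bar M}qv_1+(\kappa+\alpha-\chi)v_1^2+(\kappa+\varrho-\chi)|v_\tau|^2 .
\]
We have $\dv(\bar\rho\bar\bu)=0$ and $v\cdot\nabla_v\bar\bu=\bar u(\alpha v_1^2+\varrho|v_\tau|^2)$. So \eqref{L} gives
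\[
\bar\rho V\cdot\cL V=\tfrac12\p_t(\bar\rho|V|^2)+\dv\big(\tfrac12\bar\rho|V|^2\bar\bu+\bar\rho\bar cqv\big)+\bar\rho\bar uQ_{0,0}(V)+O(|\sigma||V|).
\]
Let $Y=(q_Y,v_Y,\sigma_Y)\in\cX^1$ solve $\cL Y+\cE^\mu\nabla_\mu Y=G$, and let $w(x)$ be smooth. Writing $\iint$ for the integral over $(0,t)\times\Omega$, we obtain
\begin{equation}\label{energy}
\begin{split}
&\frac12\Big[\int_\Omega w\bar\rho\,Y\cdot(I+\cE^0)Y\Big]_0^t+\frac12\int_0^t\Big[\int_\Sigma wa\bar\rho\,Y\cdot(A+\cE^1)Y\,dy\Big]_{L_0}^{L_1}dt'\\
&\qquad+\iint\bar\rho\Big(w\bar uQ_{0,0}(Y)-\frac{w'}2Y\cdot AY\Big)\leq C\iint(|G|+|\sigma_Y|+\delta|Y|)|Y| .
\end{split}
\end{equation}
If $w'=-2\kappa w$, the last integrand on the left is $w\bar\rho\bar u(Q_{\kappa,0}(Y)+\kappa\sigma_Y^2)$. Taking $w=1$ and $\cE^\mu=0$, and using \eqref{diss} and Gronwall's inequality, we get for $V\in\cX^1$
\begin{equation}\label{L2}
\sup_{[0,T]}\|V\|_{L^2}\leq C_T\big(\|V(0)\|_{L^2}+\|\cL V\|_{L^2((0,T)\times\Omega)}+\|\cB V\|_{L^2((0,T)\times\Sigma)}\big).
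\end{equation}

In the rest of this section we assume \eqref{A} and \eqref{N}.

\begin{lemma}\label{mult}
There are smooth functions $\kappa$ and $\chi$ on $[L_0,L_1]$, with $\chi=0$ near $L_1$, such that $Q_{\kappa,\chi}$ is positive definite in $(q,v)$ at every point.
\end{lemma}

\begin{proof}
Positivity is an open condition in $x$ and a convex condition on $(\kappa,\chi)$. By a partition of unity it suffices to treat one point at a time. If $x>0$, then $\bar M>1$, and we take $\chi=0$ and $\kappa$ large. If $x\leq0$, both quantities in \eqref{ids} are positive, and there are two cases.

If $\varrho\geq\alpha$, take $\kappa=0$ and $\chi=(\alpha-\beta)/2$. The form is then diagonal, with entries at least $(\alpha+\beta)/2$.

If $\varrho<\alpha$, take $\kappa=(\alpha-\varrho)\bar M^2$ and $\chi=\kappa+\varrho-\varepsilon$. The coefficient of $|v_\tau|^2$ is $\varepsilon$. For $\varepsilon=0$, the coefficient of $v_1^2$ is $\alpha-\varrho>0$, and the determinant of the $(q,v_1)$ block is
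\[
(\alpha-\varrho)(2\kappa+\beta+\varrho)-\frac{\kappa^2}{\bar M^2}=(\alpha-\varrho)\big(\alpha\bar M^2+\varrho(1-\bar M^2)+\beta\big)>0 .
\]
So any small $\varepsilon>0$ works.
\end{proof}

\subsection{The damping estimate}

We use the norms
\[
[f]^2=\sup_{[0,T]}\|f\|_{L^2}^2+\int_0^T\|f\|_{L^2}^2dt,\qquad X_k^2=\sup_{[0,T]}\tn V_k^2+\int_0^T\tn V_k^2dt,\qquad\|g\|_k^2=\int_0^T|g|_k^2dt .
\]
We write $\|f\|_{\rm in}$ for the $L^2$ norm of the trace at the entrance over the time interval under consideration.

\begin{lemma}\label{damping}
There are $\delta_*,C>0$, independent of $T$, such that if \eqref{H} holds with $\delta\leq\delta_*$, every solution $V\in\cX^{k+1}$ of \eqref{lin} satisfies
\begin{equation}\label{damp}
X_k\leq C\big(\|V(0)\|_{H^k}+\|g\|_k+X_0\big).
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
\cR=\|V(0)\|_{H^k}+\|g\|_k+\delta X_k+X_{k-1},\qquad\cK^2=\cR(\cR+X_k).
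\]
We shall prove $X_k\leq C\cK$. This implies $X_k\leq C\cR$. Then \eqref{damp} follows for small $\delta$ from the interpolation inequality $X_{k-1}\leq\varepsilon X_k+C_\varepsilon X_0$.

Let $|I|\leq k-1$, $Z=\Gamma^IV=(q_Z,v_Z,\sigma_Z)$ and $Y=\Gamma Z$. Since $\Gamma$ commutes with $\cL$, it follows from \eqref{sym} and \eqref{prod} that
\begin{equation}\label{ZY}
\hP Z=F,\qquad\cL Y+\cE^\mu\nabla_\mu Y=G,\qquad\tn F_1+\|G\|_{L^2}\leq C\delta\tn V_k .
\end{equation}
We denote the three components of $F$ by $F_q,F_v,F_\sigma$.

\smallskip
\emph{Step 1. The entropy.} Suppose that a tensor field $f\in\cX^1$ satisfies $|\hat Df|\leq C|f|+|h|$. Multiply $\hat Df$ by $e^{-Nx}f$ with $N$ large, and use $\hat u_1\geq c_0$. This gives
\begin{equation}\label{transport}
[f]\leq C\big(\|f(0)\|_{L^2}+[h]+\|f\|_{\rm in}\big).
\end{equation}
We have $\hat D\sigma_Z=F_\sigma$ and $\hat D\sigma_Y=\Gamma F_\sigma+O(\delta|\nabla\sigma_Z|)$. The traces of $\sigma_Z$ and $\sigma_Y$ at the entrance are derivatives of $g$ of order at most $k$. So \eqref{transport} bounds both functions. The equation for $\sigma_Z$ then bounds $\p_x\sigma_Z$. Hence
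\begin{equation}\label{ent}
[\sigma_Z]+[\p_t\sigma_Z]+[\nabla\sigma_Z]\leq C\cR .
\end{equation}

\emph{Step 2. The vorticity.} Let $\omega=dv_Z$. The second equation of $\hP Z=F$ is
\begin{equation}\label{mom}
\p_tv_Z+\iota_{\hat\bu}\omega+db_Z-\hat\theta\,d\sigma_Z=F_v .
\end{equation}
Apply $d$. By Cartan's formula, $d\iota_{\hat\bu}\omega$ is the Lie derivative of $\omega$ along $\hat\bu$. Therefore
\[
|\hat D\omega|\leq C(|\omega|+|\nabla\sigma_Z|+|\nabla F|).
\]
At the entrance, the purely tangential part of $\omega$ is the exterior derivative on $\Sigma$ of $(v_Z)_\tau$, which is given by the data. The tangential components of \eqref{mom} determine the rest of $\omega$, because $\hat u_1\geq c_0$. Apart from $F_v$, they involve only time and tangential derivatives of $\cB Z=\Gamma^Ig$. So $\|\omega\|_{\rm in}\leq C(\|g\|_k+\delta X_k)$ by the trace theorem. Now \eqref{transport} and \eqref{ent} give
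\begin{equation}\label{vort}
[\omega]\leq C\cR .
\end{equation}

\emph{Step 3. The weighted energy.} Take $\kappa,\chi$ from Lemma \ref{mult} and $w=\exp(-2\int_{L_0}^x\kappa)$. Apply \eqref{energy} to $Y$. The boundary term at the exit is nonnegative. By \eqref{diss}, \eqref{ZY} and \eqref{ent}, for every $t\leq T$,
\begin{equation}\label{weighted}
c_0\|Y(t)\|_{L^2}^2+c_0\|Y\|_{\rm in}^2+\iint w\bar\rho\bar u\,Q_{\kappa,0}(Y)\leq C\cK^2 .
\end{equation}

\emph{Step 4. The equipartition of energy.} Put $\tilde\chi=w\bar u\chi$. We claim that
\begin{equation}\label{equi}
\Big|\iint\tilde\chi\bar\rho\,(q_Y^2-|v_Y|^2)\Big|\leq C\cK^2+C\cR\|Y\|_{\rm in}.
\end{equation}
The reason is that $Y$ is almost a potential flow. Define
\[
\phi=-b_Z\quad\text{if }\Gamma=\p_t,\qquad\phi=v_Z\cdot\Gamma\quad\text{if $\Gamma$ is tangent to $\Sigma$}.
\]
Let $e$ denote any term bounded by $C(|\omega|+|\nabla\sigma_Z|+|\sigma_Y|+|F|)$, so that $[e]\leq C\cR$. By \eqref{mom}, $\p_tv_Z+db_Z=e$. If $\Gamma=\p_t$, this gives $v_Y=d\phi+e$, while $b_Y=-\p_t\phi$. If $\Gamma$ is tangent to $\Sigma$, Cartan's formula gives $v_Y=d\phi+\iota_\Gamma\omega$, while $b_Y=db_Z(\Gamma)=-\p_t\phi+e$. In both cases \eqref{W} yields
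\[
v_Y=\nabla\phi+e,\qquad\bar cq_Y=-\bar D\phi+e .
\]
Consequently
\[
q_Y^2-|v_Y|^2=-\frac{q_Y}{\bar c}\bar D\phi-v_Y\cdot\nabla\phi+O(|e||Y|).
\]
Multiply by $\tilde\chi\bar\rho$ and integrate by parts. The integral in \eqref{equi} equals
\[
\iint\tilde\chi\bar\rho\,\phi\,\Gamma H,\qquad H=\bar D\frac{q_Z}{\bar c}+\frac1{\bar\rho}\dv(\bar\rho v_Z),
\]
up to two kinds of errors. The interior errors are $O((|e|+|\phi|)|Y|)$. The boundary errors are $O(|\phi||Y|)$, and they occur at the times $0$ and $t$ and at the entrance. There is none at the exit, where $\chi=0$. We have $[\phi]\leq CX_{k-1}\leq C\cR$. At the entrance $|\phi|\leq C|\Gamma^Ig|$, so $\|\phi\|_{\rm in}\leq C\cR$. Thus all these errors obey the bound in \eqref{equi}.

Finally, the first component of $\cL Z=F-(\hP-\cL)Z$ and \eqref{ent} show that $[H]\leq C\cR$. Move $\Gamma$ from $H$ onto $\phi$. This creates boundary terms only at the times $0$ and $t$, so the remaining integral is at most $C[H]([\Gamma\phi]+[\phi])\leq C\cR X_k$. This proves \eqref{equi}.

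Now $Q_{\kappa,\chi}=Q_{\kappa,0}+\chi(q^2-|v|^2)$. Add \eqref{weighted} and \eqref{equi}, absorb the trace term, and use Lemma \ref{mult} and \eqref{ent}. We obtain
\begin{equation}\label{tang}
[\Gamma^JV]\leq C\cK\qquad\text{for all }|J|\leq k .
\end{equation}

\emph{Step 5. The derivatives across the sonic surface.} We prove by induction on $j$ that $[\p_x^j\Gamma^JV]\leq C\cK$ for $j+|J|\leq k$. The case $j=0$ is \eqref{tang}. Let $j\geq1$, and now put $Y=\p_x^j\Gamma^JV$.

Apply $\p_x^{j-1}\Gamma^J$ and $\p_x^j\Gamma^J$ to the symmetric form of \eqref{lin}. By \eqref{prod} and the induction hypothesis,
\begin{equation}\label{normal}
[AY]\leq C\cK,\qquad\cL Y+jA'Y+\cE^\mu\nabla_\mu Y=G,\qquad[G]\leq C\cK .
\end{equation}
Indeed, apart from $jA'Y$, the commutator with $\cL$ contains only derivatives of order at most $k$ with at most $j-1$ factors $\p_x$.

Let $\zeta\in C_c^\infty(L_0,L_1)$ be nonnegative and equal to $1$ near $0$. Use \eqref{energy} with $w=\zeta$, keeping the term $jA'Y$ on the left. Since $|\sigma_Y|\leq C|AY|$, we get
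\[
c_0\int_\Omega\zeta|Y(t)|^2+\iint\bar\rho\,\mathcal Q(Y)\leq C\cK(\cK+[Y]),
\]
where
\[
\mathcal Q(Y)=\zeta\big(\bar uQ_{0,0}(Y)+jY\cdot A'Y\big)-\tfrac12\zeta'Y\cdot AY .
\]
The matrix $A(x)$ is invertible for $x\neq0$. The kernel of $A(0)$ is the line $v_1=-q$, $v_\tau=0$, $\sigma=0$. On this line
\[
\mathcal Q=(\bar u'-\bar c')q^2+2j(\bar u'-\bar c')q^2=(2j+1)\,\bar u(0)\bar M'(0)\,q^2 ,
\]
which is positive. By compactness, $\mathcal Q(Y)+N|AY|^2\geq c_0|Y|^2$ on $[L_0,L_1]$ for large $N$. Also $\zeta|Y|^2+|AY|^2\geq c_0|Y|^2$. With \eqref{normal}, this gives $[Y]^2\leq C\cK(\cK+[Y])$, hence $[Y]\leq C\cK$. The induction is complete, and so $X_k\leq C\cK$.
\end{proof}

\subsection{The decay of solutions to the linearized problem}

For a function $\psi$ vanishing at the entrance, put $V_\psi=(-\bar D\psi/\bar c,\nabla\psi,0)$. Its $b$ component is $-\psi_t$, so $\cB V_\psi=0$. Since $a\bar\rho\bar u$ is constant, \eqref{L} gives $\cL V_\psi=(-\bar c\bar u\,\mathcal W\psi,0,0)$, where
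\begin{equation}\label{wave}
\mathcal W\psi=\frac{\psi_{tt}}{\bar u\bar c^2}+\frac{\psi_{tx}}{\bar c^2}+\Big(\frac{\psi_t}{\bar c^2}\Big)_x-(K\psi_x)_x-\frac{\Delta_\Sigma\psi}{\bar uR^2},\qquad K=\frac{1-\bar M^2}{\bar u}.
\end{equation}
The steady part of $\mathcal W$ is an operator of Keldysh type, as in \cite{WX}. Let $\cH=\{V\in H^1(\Omega):\cB V=0\}$.

\begin{lemma}\label{modes}
If $V\in\cH$, $\operatorname{Re}\lambda\geq0$ and $\cL(e^{\lambda t}V)=0$, then $V=0$.
\end{lemma}

\begin{proof}
The last equation is $\lambda\sigma+\bar u\p_x\sigma=0$, so $\sigma=0$. The second equation is then $\lambda v+\iota_{\bar\bu}dv+db=0$. Put $\psi=\int_{L_0}^xv_1dx$. The $x$-component of this equation gives $b=-\lambda\psi$. The form $\xi=v-d\psi$ has no $dx$ component. Its coordinate components solve $\lambda\xi+\bar u\p_x\xi=0$ and vanish at $x=L_0$. So $v=d\psi$, $\psi\in H^2$, and $\mathcal W(e^{\lambda t}\psi)=0$.

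Let $f\in H^2(L_0,L_1)$ be the coefficient of $\psi$ along an eigenfunction of $-\Delta_\Sigma$ with eigenvalue $\nu\geq0$. Then $f(L_0)=0$ and
\begin{equation}\label{ode}
(Kf')'-\lambda\bar c^{-2}f'-\lambda(\bar c^{-2}f)'=\Big(\frac{\lambda^2}{\bar u\bar c^2}+\frac\nu{\bar uR^2}\Big)f .
\end{equation}
Multiply by $\overline{\lambda f}$, integrate over $(L_0,0)$ and take the real part. As $K(0)=0$,
\[
\operatorname{Re}\lambda\int_{L_0}^0\Big(K|f'|^2+\Big(\frac{|\lambda|^2}{\bar u\bar c^2}+\frac\nu{\bar uR^2}\Big)|f|^2\Big)dx+\frac{|\lambda|^2|f(0)|^2}{\bar c^2(0)}=0 .
\]
Thus $f(0)=0$ if $\lambda\neq0$. If $\lambda=0$, multiplication by $\bar f$ gives $f=0$ on $[L_0,0]$, so again $f(0)=0$.

Next, multiply \eqref{ode} by $2\bar f'$ and take the real part:
\[
(K|f'|^2)'+(K'-4\bar c^{-2}\operatorname{Re}\lambda)|f'|^2=O(|f||f'|).
\]
Integrate over $(-\eta,\eta)$ with $\eta$ small. We have $K(\eta)<0<K(-\eta)$ and $K'(0)<0$. Using $f(0)=0$ and Poincar\'e's inequality, we find
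\[
\int_{-\eta}^\eta|f'|^2\leq C\int_{-\eta}^\eta|f||f'|\leq C\eta\int_{-\eta}^\eta|f'|^2 .
\]
So $f=0$ near $0$. Away from $0$ the equation \eqref{ode} is regular, hence $f\equiv0$.
\end{proof}

By fact (a), the problem $\cL V=0$, $\cB V=0$ defines a strongly continuous semigroup $\mathsf S(t)$ on $\cH$.

\begin{lemma}\label{semigroup}
There is $\mu_0>0$ such that $\|\mathsf S(t)\|_{\cH\to\cH}\leq Ce^{-\mu_0t}$.
\end{lemma}

\begin{proof}
By density, \eqref{damp} with $k=1$ and $g=0$ holds for $V(t)=\mathsf S(t)V_0$, $V_0\in\cH$. Choose $t_1\in[0,T]$ with $\|V(t_1)\|_{H^1}\leq T^{-1/2}X_1$. Apply \eqref{damp} on $[0,T]$ and on $[t_1,T]$, and bound $X_0$ by \eqref{L2}. This yields
\[
\|\mathsf S(T)V_0\|_{H^1}\leq CT^{-1/2}\|V_0\|_{H^1}+C_T\|V_0\|_{L^2}.
\]
Fix $T$ with $CT^{-1/2}\leq\frac14$. Since $\cH$ embeds compactly in $L^2$, there is an orthogonal projection $\Pi$ of finite rank in $\cH$ with $C_T\|I-\Pi\|_{\cH\to L^2}\leq\frac14$. Then $\|\mathsf S(T)-\mathsf S(T)\Pi\|\leq\frac12$.

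A strongly continuous semigroup which at some time is at distance less than $1$ from a compact operator is quasi-compact. A quasi-compact semigroup decays exponentially in norm if its generator has no eigenvalue with $\operatorname{Re}\lambda\geq0$; see \cite[Section V.3]{EN}. Lemma \ref{modes} excludes such eigenvalues.
\end{proof}

\begin{proposition}\label{robust}
There are $\delta_0,\mu,C>0$, independent of $T$, such that if \eqref{H} holds with $\delta\leq\delta_0$, every solution $V\in\cX^{k+1}$ of \eqref{lin} satisfies
\[
\|V(t)\|_{H^k}\leq Ce^{-\mu t}\|V(0)\|_{H^k}+C\sup_{t'\leq t}e^{-\mu(t-t')}|g(t')|_k\qquad(0\leq t\leq T).
\]
\end{proposition}

\begin{proof}
Let $T_0\geq1$ be chosen below. Consider a time interval of length at most $T_0$. Translate it so that it starts at $0$, and let $g_*$ be the supremum of $|g|_k$ on it.

Choose $V^\flat$ with $\cB V^\flat=g(0)$ and $\|V^\flat\|_{H^1}\leq Cg_*$. Then $V(0)-V^\flat\in\cH$. The difference $V-\mathsf S(t)(V(0)-V^\flat)$ has initial value $V^\flat$ and boundary data $g$. Its image under $\cL$ is $\cL V$, and $\|\cL V\|_{L^2}\leq C\delta\tn V_1$. So \eqref{L2} and Lemma \ref{semigroup} give
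\begin{equation}\label{low}
X_0\leq C\|V(0)\|_{H^1}+C_{T_0}(g_*+\delta X_1),
\end{equation}
with $C$ independent of $T_0$. Insert this into \eqref{damp}. If $\delta$ is small in terms of $T_0$, we get
\begin{equation}\label{step}
X_k\leq C_1\|V(0)\|_{H^k}+C_{T_0}g_*,
\end{equation}
where $C_1\geq1$ does not depend on $T_0$.

If the interval has length $T_0$, choose $t_1$ in it with $\|V(t_1)\|_{H^k}\leq T_0^{-1/2}X_k$. Applying \eqref{step} once more, on $[t_1,T_0]$, gives
\[
\|V(T_0)\|_{H^k}\leq C_1^2T_0^{-1/2}\|V(0)\|_{H^k}+C_{T_0}g_* .
\]
Fix $T_0=4C_1^4$, so that the first factor is $\frac12$, and then fix $\delta_0$. Iterate over consecutive intervals of length $T_0$, and use \eqref{step} on the last incomplete one. The estimate follows for any $\mu>0$ with $e^{\mu T_0}<2$.
\end{proof}

\section{The nonlinear stability}\label{nonlinear}

\subsection{Proof of Theorem \ref{main}}

Let $W$ be the local smooth solution given by fact (b). Suppose that $\|W\|_{H^s}\leq\delta_1$ on $[0,T]$, with $\delta_1$ small. The equations give $\tn W_s\leq C\delta_1$. As noted in Section \ref{reform}, $V=W$ solves \eqref{lin} with $\hat W=W$, and \eqref{H} holds with $k=s$ and $\delta=C\delta_1$.

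Fix $\delta_1$ so that Proposition \ref{robust} applies. Then \eqref{est1} holds on $[0,T]$. In particular $\|W\|_{H^s}\leq C\epsilon_0\leq\delta_1/2$ if $\epsilon_0$ is small. By continuity and fact (b), the solution is global and \eqref{est1} holds for all $t$.

Now let $W,\tilde W\in\cX^s$ be two solutions which are small in $H^s$. Subtracting their equations shows that $V=W-\tilde W$ solves \eqref{lin} with $\hat W=W$ and boundary data $g-\tilde g$. The matrix $E$ is a smooth function of $W$, $\tilde W$ and the first derivatives of $\tilde W$, and it vanishes when all of these vanish. Since $s-1\geq2$,
\[
\tn E_{s-1}\leq C(\tn W_s+\tn{\tilde W}_s).
\]
After decreasing $\epsilon_0$, Proposition \ref{robust} with $k=s-1$ gives \eqref{est2}. \qed

\subsection{Proof of Corollary \ref{steady}}

Let $\vartheta(t)$ be smooth, equal to $0$ near $t=0$ and to $1$ for $t\geq1$. The data $(0,\vartheta g)$ are admissible. Their solution $W^*$ satisfies $\|W^*(t)\|_{H^s}\leq C\|g\|_{H^s}$. For $t\geq1$ and $t'>0$, the solutions $W^*(t+t')$ and $W^*(t)$ have the same boundary data. By \eqref{est2}, their difference is $O(e^{-\mu t})$ in $H^{s-1}$, uniformly in $t'$.

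Hence $W^*(t)$ converges in $H^{s-1}$ to a limit $W_g$, and $\|W_g\|_{H^s}\leq C\|g\|_{H^s}$. Passing to the limit in the equations and the boundary conditions shows that $W_g$ is a steady solution. The proof of \eqref{est2} required only small solutions in $\cX^s$. So it gives both the uniqueness of $W_g$ and the convergence to it.

Finally, $|\bu|/c-\bar M=O(\|g\|_{H^s})$ in $C^1$. We have $\bar M'(0)>0$, and $\bar M\neq1$ for $x\neq0$. The statement on the sonic set follows from the implicit function theorem. \qed

\subsection{Proof of Theorem \ref{flux}}

Define $q$ by
\begin{equation}\label{newq}
\rho u_1-\bar\rho\bar u=\bar\rho(v_1+\bar Mq)+\bar u\,\p_S\rho(\bar p,\bar S)\,\sigma .
\end{equation}
This is a smooth change of unknowns because $\bar u>0$, and again $q=(p-\bar p)/(\bar\rho\bar c)+O(|W|^2)$. Therefore the system keeps the symmetric form \eqref{sym} with the same $\cL$, and the entropy equation is unchanged. The new boundary operator is linear. On its kernel $v_1=-\bar Mq$ and $V\cdot AV=-\bar u(1-\bar M^2)q^2$, so \eqref{diss} still holds.

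On $[L_0,0]$ we now have $\alpha>0$, $\beta\geq0$ and $\varrho\geq0$. For small $\kappa>0$,
\[
(\kappa+\beta)(\kappa+\alpha)\geq\kappa\alpha>\kappa^2/\bar M^2,\qquad\kappa+\varrho>0 .
\]
Hence Lemma \ref{mult} holds with $\chi\equiv0$. Steps 2 and 4 in the proof of Lemma \ref{damping} are then not needed. The other steps use the boundary condition only through \eqref{diss} and the prescribed entropy. So \eqref{damp} holds.

Moreover, \eqref{transport} for $\sigma$ and \eqref{energy} for $Y=V$, with the weight of Step 3, give directly
\[
X_0\leq C(\|V(0)\|_{L^2}+\|g\|_0).
\]
This replaces \eqref{low}. The rest of the proof of Proposition \ref{robust} and the two preceding subsections apply unchanged. \qed

\section{The necessity of the condition \eqref{N}}\label{necessity}

Assume \eqref{A}, and suppose that \eqref{N} fails. Since $\Lambda'(0)\leq0$, there is $x_0\in[L_0,0]$ with $\Lambda'(x_0)=0$.

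\begin{lemma}\label{packet}
There is $c_0>0$ with the following property. For every $T>0$ there is a complex valued solution of $\cL V=0$, $\cB V=0$ with $0\neq V(0)\in C_c^\infty(\Omega)$ and
\[
\|V(T)\|_{H^s}\geq c_0\|V(0)\|_{H^s}.
\]
\end{lemma}

\begin{proof}
We construct an approximate solution $V_\psi$, and let $V$ be the exact solution with the same initial value. By \eqref{L2},
\begin{equation}\label{approx}
\|V(T)-V_\psi(T)\|_{L^2}\leq C_T\|\mathcal W\psi\|_{L^2((0,T)\times\Omega)}.
\end{equation}

\emph{Case 1: $x_0=0$.} Then $\bar M'(0)=0$, so $K=O(x^2)$ and $K'=O(|x|)$. Fix a real $\varphi\in C_c^\infty(\mathbb R)$, $\varphi\neq0$, and for small $\eta$ take
\[
\psi=\eta\,\varphi^{(s-1)}(x/\eta).
\]
Then $\mathcal W\psi=-(K\psi_x)_x$ is $O(\eta)$ and is supported where $|x|\leq C\eta$. So the right side of \eqref{approx} is at most $C_T\eta^{3/2}$. Also $\|V(0)\|_{H^s}\leq C\eta^{1/2-s}$. Test the component $v_1(T)$ of $V(T)$ against $\varphi^{(s)}(x/\eta)$ and integrate by parts $s$ times:
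\[
c_0\eta-C_T\eta^2\leq\Big|\int_\Omega v_1(T)\,\varphi^{(s)}(x/\eta)\,dx\,dy\Big|\leq C\eta^{s+1/2}\|V(T)\|_{H^s}.
\]
The lemma follows for $\eta$ small in terms of $T$.

\smallskip
\emph{Case 2: $x_0<0$.} In the subsonic region put
\[
t_*=t+\int_{x_0}^x\frac{\bar u}{\bar c^2-\bar u^2}dx,\qquad\tilde\p=\p_x-\frac{\bar u}{\bar c^2-\bar u^2}\p_t ,
\]
so that $\tilde\p t_*=0$. Completing the square in \eqref{wave} gives
\begin{equation}\label{static}
\bar u(\bar c^2-\bar u^2)\mathcal W\psi=\psi_{tt}-\bar u(\bar c^2-\bar u^2)\tilde\p(K\tilde\p\psi)-\Lambda\Delta_\Sigma\psi .
\end{equation}
Let $\varphi(t,z)$ solve the Schr\"odinger equation
\begin{equation}\label{schr}
2i\varphi_t=\frac{(\bar c^2-\bar u^2)^2}{\bar c^2}(x_0)\,\varphi_{zz}-\frac{\Lambda''(x_0)}{2\Lambda(x_0)}z^2\varphi ,
\end{equation}
with a fixed odd initial value $0\neq\varphi(0,\cdot)\in C_c^\infty(\mathbb R\setminus\{0\})$. The flow of a real quadratic Hamiltonian is smooth in time on the Schwartz class and preserves the $L^2$ norm \cite[Chapter 4]{Folland}. By uniqueness, $\varphi$ remains odd. Hence its $L^2$ norm on each half line is conserved.

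Let $\Xi(y)$ be an $L^2$ normalized eigenfunction of $-\Delta_\Sigma$ with a large eigenvalue $\nu$, and put $\lambda=(\nu\Lambda(x_0))^{1/2}$. Let $\zeta(x)$ be a fixed cut-off function which equals $1$ near $x_0$ and is supported in $x<0$. If $x_0>L_0$, we also require $\zeta=0$ near $L_0$. Set
\[
\psi=\zeta(x)\,e^{i\lambda t_*}\varphi(t,z)\,\Xi(y),\qquad z=\lambda^{1/2}(x-x_0).
\]
Then $\psi$ vanishes at the entrance; for $x_0=L_0$ this is because $\varphi$ is odd. By \eqref{schr}, $\varphi_t(0,\cdot)$ is supported in the support of $\varphi(0,\cdot)$. So $V_\psi(0)\in C_c^\infty(\Omega)$ for large $\lambda$.

Since $\Lambda'(x_0)=0$,
\[
\nu\Lambda(x)=\lambda^2+\lambda\frac{\Lambda''(x_0)}{2\Lambda(x_0)}z^2+O(\lambda^{1/2}|z|^3).
\]
Insert $\psi$ into \eqref{static}. The terms of order $\lambda^2$ cancel, and the terms of order $\lambda$ cancel by \eqref{schr}. What remains is bounded by $C_T\lambda^{1/2}(1+|z|)^{-1}|\Xi|$. So the right side of \eqref{approx} is at most $C_T\lambda^{1/4}$.

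The first component of $V_\psi$ is a function of $(t,x)$ times $\Xi(y)$, and its leading term is $-i\lambda\bar c(\bar c^2-\bar u^2)^{-1}\psi$. By the conservation law for $\varphi$, its $L^2$ norm at time $T$ is $(c_1+o(1))\lambda^{3/4}$ as $\lambda\to\infty$, with $c_1>0$ independent of $T$. By \eqref{approx}, the projection on $\Xi$ of the first component of $V(T)$ has norm at least $\frac12c_1\lambda^{3/4}$ for large $\lambda$. Therefore
\[
\|V(T)\|_{H^s}\geq c_0\nu^{s/2}\lambda^{3/4}.
\]
On the other hand $\|V(0)\|_{H^s}\leq C\lambda^{s+3/4}$, and $\nu$ is a fixed multiple of $\lambda^2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that $\epsilon_0$ and $\varkappa$ exist. Let $V$ be a real solution of $\cL V=0$, $\cB V=0$ with $V(0)\in C_c^\infty(\Omega)$. Let $W^\epsilon$ be the nonlinear solution with initial value $\epsilon V(0)$. Then $W^\epsilon/\epsilon$ is bounded in $H^s$, so $\cL W^\epsilon=O(\epsilon^2)$ in $L^2$. By \eqref{L2}, $W^\epsilon(T)/\epsilon\to V(T)$ in $L^2$ as $\epsilon\to0$. The lower semicontinuity of the $H^s$ norm gives
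\[
\|V(T)\|_{H^s}\leq\varkappa(T)\|V(0)\|_{H^s}.
\]
Taking real and imaginary parts, the same holds for complex solutions. This contradicts Lemma \ref{packet} as soon as $\varkappa(T)<c_0$.
\end{proof}

\end{document}
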